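\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\nst}{n_{\mathrm{st}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Stable solutions to the thin one-phase problem]{Regularity and rigidity of stable solutions to the thin one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35R11, 35B35, 49Q10}
\keywords{Thin one-phase problem, fractional Laplacian, stable solutions, density estimates, Bernstein theorem.}

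\begin{abstract}
We study stable solutions of the one-phase problem for $(-\Delta)^s$, which is the blow-up model of fractional spectral shape optimization. For all $n\ge2$ and $s\in(0,1)$, we show that stability gives the perimeter bound, the non-degeneracy and both density estimates known for minimizers. Limits of stable solutions are then smooth outside a set of dimension at most $n-\nst$, where $\nst$ is the first dimension with a non-flat stable cone.

When $n<\nst$, we prove that entire stable solutions are half-space solutions, and that every other entire solution which is stable outside a compact set is radial and vanishes on a ball. Since we also show that $\nst\ge3$, and $\nst\ge4$ for $s\le1/4$, this classification holds in $\R^2$ for every $s$ and in $\R^3$ for $s\le 1/4$.
\end{abstract}
\maketitle

\section{Introduction}

Tortone \cite{T} proved that the optimal sets for sums of eigenvalues of the fractional Laplacian are modelled, near each boundary point, on minimizers of the thin one-phase functional
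$$
\J(u)=[u]^2_{H^s(\R^n)}+\Lambda\,|\{u>0\}| .
$$
We normalize $\Lambda=\Gamma(1+s)^2$. The Euler--Lagrange equation in an open set $D\subset\R^n$ is then
\begin{equation}\label{FB}
\begin{cases}
(-\Delta)^su=0&\text{in }\Omega\cap D,\\
u/d^s=1&\text{on }F(u):=\partial\Omega\cap D,
\end{cases}
\end{equation}
where $u\ge0$, $\Omega=\{u>0\}$ and $d$ is the distance from $\partial\Omega$.

The free boundary of a minimizer is smooth outside a set of dimension at most $n-n^*$, with $n^*\ge3$; see \cite{CRS,DS,DSS,EKPSS,BRW,Ly}. This theory, like the one in \cite{T}, starts from non-degeneracy and density estimates. These are proved by comparison with competitors whose positivity set is very different from $\Omega$. Such competitors are not available for a solution which is only known to be \emph{stable}, that is, to have nonnegative second variation.

For the Laplacian, the theory of stable solutions is very recent. Kamburov and Wang \cite{KW} proved non-degeneracy. The density estimate for the zero set is false, as the functions $(|x_n|-\eps)_+$ show, and this is the main obstacle to a Bernstein type theorem. Entire stable solutions were classified by Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS} in $\R^3$, and by Fern\'andez-Real and Serra \cite{FS} in $\R^4$. Long and Zhou \cite{LZ} reduced the question to cones, which by \cite{O} settles it for $n\le6$.

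For $s\in(0,1)$, Fern\'andez-Real and Ros-Oton \cite{FR} computed the second variation. They proved that stable \emph{homogeneous} solutions are flat when $n=2$, and when $n\le5$ under axial symmetry, and they conjectured that all of them are flat when $n\le6$. To our knowledge, a priori estimates, compactness and a reduction to cones were not known for general stable solutions of \eqref{FB}. We establish them here.

\subsection*{Main results and organization of the paper}
Throughout, $n\ge2$ and $s\in(0,1)$.

\begin{defn}\label{def}
Let $u\ge0$ satisfy $[u]_{C^{0,s}(\R^n)}<\infty$. We call $u$ a \emph{classical solution} in $D$ if $\Omega$ is a $C^\infty$ subgraph near each point of $F(u)$ and \eqref{FB} holds. We call it \emph{stable} in $D$ if moreover
\begin{equation}\label{var}
\frac{d^2}{dt^2}\Big|_{t=0}\J(u_t)\ge0,\qquad u_t(x)=\big((1+t\varphi)u\big)(x+t\xi(x)),
\end{equation}
for all $\xi\in C_c^\infty(D;\R^n)$ and $\varphi\in C^\infty_c(D)$.
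\end{defn}

Thus both the set and the function are allowed to vary. The \emph{half-space solutions} are the functions $(x\cdot e-t)_+^s$ with $|e|=1$. We denote by $\nst=\nst(s)\le\infty$ the least $n\ge2$ for which there is a nonzero $s$-homogeneous classical stable solution in $\R^n\setminus\{0\}$ that is not a half-space solution.

Our first result gives bounds which do not depend on the smoothness of $F(u)$.

\begin{thm}\label{main1}
Let $u$ be a classical stable solution in $\B_1$, with $[u]_{C^{0,s}(\R^n)}\le M$ and $0\in F(u)$. There are $c,C>0$, depending only on $n,s,M$, such that for all $r\in(0,1/2]$
$$
\mathcal H^{n-1}(F(u)\cap\B_r)\le Cr^{n-1},\qquad
c\le\frac{|\Omega\cap\B_r|}{|\B_r|}\le1-c,\qquad
\sup_{\B_r}u\ge cr^s .
$$
\end{thm}

These bounds lead to a partial regularity theorem of the same form as for minimizers.

\begin{thm}\label{main2}
Let $u_k$ be classical stable solutions in $D$ with $[u_k]_{C^{0,s}(\R^n)}\le M$, converging locally uniformly in $\R^n$ to $u\not\equiv0$. Then $u$ is a classical stable solution in $D\setminus\Sing(u)$, where $\Sing(u)\subset F(u)$ is relatively closed and
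\begin{itemize}
\item if $n<\nst$, then $\Sing(u)=\emptyset$;
\item if $n\ge\nst$, then $\dim_{\mathcal H}\Sing(u)\le n-\nst$.
\end{itemize}
Moreover, if $n<\nst$, the free boundary in Theorem \ref{main1} is a $C^{1,\alpha}$ graph in a ball $\B_{r_0}$, where $r_0$ and the bound on its norm depend only on $n,s,M$.
\end{thm}

The next statement is the Bernstein type theorem for \eqref{FB}.

\begin{thm}\label{main3}
Let $n<\nst$, and let $u$ be a classical solution in $\R^n$ with $F(u)\ne\emptyset$.
\begin{enumerate}
\item[1.] If $u$ is stable in $\R^n$, it is a half-space solution.
\item[2.] If $u$ is stable outside a compact set, then either it is a half-space solution, or $\{u=0\}$ is a closed ball and $u$ is radial about its center.
\end{enumerate}
\end{thm}

The last alternative does occur: take a suitable multiple of $1-p$, where $p$ is the $s$-capacitary potential of a ball. Finally, we bound $\nst$ from below. The planar case is already in \cite{FR}.

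\begin{thm}\label{main4}
We have $\nst\ge3$ for all $s\in(0,1)$, and $\nst\ge4$ for $s\in(0,1/4]$.
\end{thm}

\begin{rem}
Minimizing cones are stable, so $n^*\ge\nst$. For $s\le1/4$, the singular set in \cite[Theorem 1.2]{T} is therefore empty in $\R^3$. We do not reach the conjecture $\nst\ge7$ of \cite{FR}, and the restriction $s\le1/4$ comes from our proof. It is used only in Section \ref{cones}. Any improvement of Theorem \ref{main4} enlarges the range of Theorems \ref{main2} and \ref{main3}.
\end{rem}

We start from a nonlocal inequality of Sternberg--Zumbrun type \cite{SZ}. It gives a $BV$ bound, as in the work of Cinti, Serra and Valdinoci \cite{CSV} on nonlocal minimal surfaces. The route from there to a blow-down is the one taken by Cabr\'e, Cinti and Serra \cite{CCS} for the fractional Allen--Cahn equation. The new difficulty is that $u$ may be small, or almost constant, while one phase consists of many tiny pieces. We show that a piece of size $r$ uses an amount $r^{n-2}$ of the quantity controlled by stability, and we turn this into a decay estimate. A count of bad balls by means of stability is also used in \cite{CFFS}.

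For cones we use radial Hardy weights, as in \cite{CJK,DDW,FR}, together with a test field that vanishes on the flat solution and a calibration on the sphere. Stable cones for the fractional perimeter in $\R^3$ are treated in the recent preprints \cite{Ts,X}.

Section \ref{second} puts the second variation in a convenient form. Theorem \ref{main1} is proved in Section \ref{local} and Theorem \ref{main2} in Section \ref{blow}. Section \ref{cones} contains the proof of Theorem \ref{main4}, and Section \ref{entire} that of Theorem \ref{main3}.

\subsection*{Notations}
Balls of $\R^n$ are denoted by $\B_r(x)$, and upper half-balls of $\R^{n+1}$ by $B_r^+$. In double integrals a prime means evaluation at the second variable $x'$, and kernels are evaluated at $x-x'$. We write $L=(-\Delta)^s$, with kernel $K(z)=C(n,s)|z|^{-n-2s}$, and
$$
[v]^2=[v]^2_{H^s(\R^n)}=\frac12\iint(v-v')^2K,\qquad \omega(x)=(1+|x|)^{-n-2s}.
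$$
The Riesz potential $I_{2s}$ is the inverse of $L$. The operator $L_\eps v=v\int K_\eps-K_\eps*v$ has the kernel $K_\eps(z)=C(n,s)(|z|^2+\eps^2)^{-(n+2s)/2}$, which increases to $K$ as $\eps\to0$.

Given $u$, we set $Z=\{u=0\}$ and $u^{(r)}(x)=r^{-s}u(rx)$, and $\nu$ is the inner normal of $\Omega$. We also write
$$
V=\nabla u,\qquad N=V/|V|,\qquad P=|V||V'|-V\cdot V'\ge0,
$$
with $N=0$ at the points of $\Omega$ where $V=0$. For the maximum principle, interior estimates and Liouville's theorem for $L$ we refer to \cite{FRb}.

\section{Properties of the second variation}\label{second}

This Section rewrites \eqref{var} in terms of the explicit kernel $K$. We first collect some standard consequences of the equation in $\Omega$.

\begin{lem}\label{basic}
Let $u\ge0$ satisfy $[u]_{C^{0,s}(\R^n)}\le M$ and $Lu=0$ in $\Omega\cap D$.
\begin{enumerate}
\item[(i)] $\rho:=-Lu$ is a nonnegative measure in $D$, carried by $Z$. If $\B_{2r}(x)\subset D$, then $\rho(\B_r(x))\le CMr^{n-s}$.
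\item[(ii)] $u\in H^s_\loc(D)$, and for $\zeta\in C^\infty_c(D)$ and $c\in\R$,
\begin{equation}\label{cacc}
[\zeta(u-c)]^2=\frac12\iint(u-c)(u'-c)(\zeta-\zeta')^2K+c\int\zeta^2d\rho .
\end{equation}
\item[(iii)] If $u_k$ satisfy these hypotheses and $u_k\to u$ locally uniformly in $\R^n$, then so does $u$, and $\zeta u_k\to\zeta u$ in $H^s(\R^n)$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $(u-\delta)_+$ are $s$-subharmonic in $D$, hence so is $u$. For the bound in (i), write $\int\zeta\,d\rho=-\int(u-u(x))L\zeta$ with a cut-off $\zeta$ at scale $r$.

Testing the equation with $\zeta^2(u-\delta)_+$ and letting $\delta\to0$ gives $u\in H^s_\loc(D)$ and $\langle Lu,\zeta^2u\rangle=0$. Then \eqref{cacc} follows from
$$
(\zeta v-\zeta'v')^2=(v-v')(\zeta^2v-\zeta'^2v')+vv'(\zeta-\zeta')^2,\qquad v=u-c .
$$
In (iii) the equation passes to the limit. By \eqref{cacc} with $c=0$ we have $[\zeta u_k]\to[\zeta u]$, so weak convergence is strong.
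\end{proof}

\begin{rem}
For solutions in $\R^n$ with $F(u)\neq\emptyset$, the H\"older bound holds automatically, with $M=M(n,s)$. Indeed, let $x\in\Omega$ and $d=d(x)$. Poisson's formula in $\B_d(x)$ gives $u(z)\ge2^{-n}(1-|z-x|^2/d^2)^su(x)$ and $|\nabla u(x)|\le Cu(x)/d$. The first inequality and the free boundary condition give $u(x)\le2^nd^s$.
\end{rem}

Since $[u]$ may be infinite, we specify the meaning of \eqref{var}. Let $u$ be as in Lemma \ref{basic}, and let $\zeta\in C_c^\infty(D)$ equal $1$ near the supports of $\xi$ and $\varphi$. The increment of $[\,\cdot\,]^2$ is
$$
\E(t)=[\zeta u_t]^2-[\zeta u]^2+2\int(u_t-u)\,L\big((1-\zeta)u\big),
$$
which does not depend on $\zeta$. For a measurable set $E$, we denote by $\delta\J(u,E)$ and $\delta^2\J(u,E)$ the first two derivatives at $t=0$ of
$$
\E(t)+\Lambda\int\big(\chi_E(x+t\xi(x))-\chi_E(x)\big)dx .
$$
In \eqref{var} one takes $E=\Omega$.

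After the change of variables $x\mapsto x+t\xi(x)$, no $t$-derivative falls on $u$ or $\chi_E$. Hence $\delta\J$ and $\delta^2\J$ are continuous under the convergence of Lemma \ref{basic}(iii) together with $L^1_\loc$ convergence of the sets. Also, let $\E_\eps$ be defined with $K_\eps$ in place of $K$. Since $|z|^j|D^jK_\eps(z)|\le C_jK(z)$, the derivatives of $\E_\eps$ at $0$ converge to those of $\E$.

If $F(u)$ is smooth, then $u/d^s$ is smooth up to $F(u)$ by \cite{G,AR}. The first variation is
\begin{equation}\label{first}
\delta\J(u,\Omega)=\Lambda\int_{F(u)}\big(1-(u/d^s)^2\big)\,\xi\cdot\nu\,d\mathcal H^{n-1};
\end{equation}
see \cite[Section 2]{FR} and \cite{DFW}. So a classical solution is critical. It satisfies $V\in L^1_\loc(D)$ and
\begin{equation}\label{deps}
\delta_\eps(Y):=2\int(Y\cdot V)\,L_\eps u\longrightarrow\Lambda\int_\Omega\dv Y\qquad\text{for all }Y\in C_c^\infty(D;\R^n).
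\end{equation}
Moreover $d^{1-s}V$ is smooth up to $F(u)$, where it equals $s\nu$. We may therefore extend $N$ smoothly across $F(u)$, and $N=\nu$ there.

We call a vector or matrix field \emph{admissible} if it is bounded, compactly supported in $D$, and smooth near $F(u)$. For an admissible $\xi$ we put
$$
\Q_\eps(\xi)=\int G\,\big(\xi\cdot K_\eps*V-K_\eps*G\big),\qquad G=\xi\cdot V,
$$
where $K_\eps*V$ means $\nabla K_\eps*u$. We will also use the commutator
$$
[L,\varphi]u=L(\varphi u)-\varphi Lu=uL\varphi+\int(u'-u)(\varphi-\varphi')K\,dx' .
$$
It is locally bounded because $u\in C^{0,s}$, and it is the locally uniform limit of $[L_\eps,\varphi]u$.

\begin{prop}\label{stab}
Let $u$ be a classical stable solution in $D$. Let $\xi$ be admissible, with $G=\xi\cdot V$ locally Lipschitz in $\Omega$. Then $\Q(\xi)=\lim_{\eps\to0}\Q_\eps(\xi)$ exists, and for all $\varphi\in C^\infty_c(D)$
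\begin{equation}\label{ineq}
\Q(\xi)+[\varphi u]^2+2\int G\,[L,\varphi]u\ \ge\ 2\Lambda\int_{F(u)}\varphi\,\xi\cdot\nu\,d\mathcal H^{n-1}.
\end{equation}
Moreover, for every admissible field $\Theta$ of antisymmetric matrices,
\begin{equation}\label{anti}
\lim_{\eps\to0}\int(\Theta V)\cdot K_\eps*V=0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1 - Smooth fields.} Suppose for a moment that $u$ and $\xi$ are smooth everywhere. Then
$$
\tfrac12\E_\eps''(0)=\int(G+\varphi u)L_\eps(G+\varphi u)+\int\big(D^2u(\xi,\xi)+2\xi\cdot\nabla(\varphi u)\big)L_\eps u .
$$
With $Y=\dv(\xi\otimes\xi)$ we have $D^2u(\xi,\xi)=\dv(G\xi)-Y\cdot V$. We also have
\begin{equation}\label{Qalt}
\int G\,L_\eps G-\int G\,\xi\cdot L_\eps V=\Q_\eps(\xi),
\end{equation}
since the terms containing $\int K_\eps$ cancel. An integration by parts now gives
\begin{align*}
\tfrac12\E_\eps''(0)={}&\Q_\eps(\xi)+\int\varphi u\,L_\eps(\varphi u)+2\int G\,[L_\eps,\varphi]u\\
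&+2\int u\,(\xi\cdot\nabla\varphi)L_\eps u+\delta_\eps\big(2\varphi\xi-\tfrac12Y\big).
\end{align*}
Our solution is continuous and lies in $W^{1,1}_\loc(D)$, so this last identity extends to it by mollification.

Let $\eps\to0$. The fourth term tends to zero because $u\rho=0$. The volume contributes $\frac\Lambda2\int_\Omega\dv Y$ to $\frac12\delta^2\J$, and by \eqref{deps} this cancels the term in $Y$. Thus $\Q(\xi)$ exists, and the difference of the two sides of \eqref{ineq} is $\frac12\delta^2\J(u,\Omega)\ge0$.

\emph{Step 2 - Admissible fields.} Take $\xi_0\in C^\infty_c(D;\R^n)$ equal to $\xi$ near $F(u)$. Set $G_0=\xi_0\cdot V$ and $g=G-G_0$. The function $g$ is Lipschitz and compactly supported in $\Omega\cap D$. The cancellation used in \eqref{Qalt} gives
$$
\Q_\eps(\xi)-\Q_\eps(\xi_0)=\int g\,L_\eps g+2\int g\,L_\eps G_0-\int(G\xi-G_0\xi_0)\cdot L_\eps V .
$$
Since $L_\eps V\to\nabla Lu=0$ locally uniformly in $\Omega\cap D$, the right-hand side tends to $[g]^2+2\int g\,LG_0$. If $g$ is smooth, \eqref{ineq} for $(\xi,\varphi)$ is therefore the same inequality as \eqref{ineq} for $(\xi_0,\varphi+g/u)$. The general case follows by mollifying $g$.

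\emph{Step 3 - Proof of \eqref{anti}.} As $\Theta V\cdot V=0$, the integral equals $-\int\Theta V\cdot L_\eps V$. This tends to zero if $\Theta$ is supported away from $F(u)$. If $\Theta$ is smooth, we mollify and integrate by parts as in Step 1. The integral then equals $\frac12\delta_\eps(Y)$ with $Y_j=\sum_i\partial_i\Theta_{ij}$, and $\dv Y=0$. We conclude by \eqref{deps} and a partition of unity.
\end{proof}

\section{Perimeter bound, density estimates and non-degeneracy}\label{local}

Here we prove Theorem \ref{main1}. All solutions satisfy $[u]_{C^{0,s}(\R^n)}\le M$, and constants depend only on $n,s,M$. The central quantity is
$$
I(A)=\iint_{A\times A}PK .
$$
It is superadditive on disjoint sets, and $I(\B_r)$ for $u$ equals $r^{n-2}$ times $I(\B_1)$ for $u^{(r)}$.

\subsection{The perimeter bound}

\begin{lem}\label{SZ}
Let $u$ be a classical stable solution in $\B_4$ which vanishes at some point of $\overline{\B_1}$. Then for every $c\ge0$
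\begin{equation}\label{Ibound}
I(\B_1)\le C(1+c)\int|u-c|\,\omega+Cc\,\rho(\B_4),
\end{equation}
and $\int_{\B_1}|V|\le C$. If $u$ is a classical stable solution in $\B_8$, then also $\mathcal H^{n-1}(F(u)\cap\B_1)\le C$.
\end{lem}

\begin{proof}
Fix nonnegative cut-offs $\eta\in C^\infty_c(\B_2)$ and $\zeta\in C_c^\infty(\B_4)$, equal to $1$ on $\B_1$ and $\B_3$ respectively. Put $w=\zeta(u-c)$ and $\tilde w=(1-\zeta)(u-c)$. Splitting $V=\nabla w+\nabla\tilde w$ and symmetrizing, we find
\begin{equation}\label{split}
\Q_\eps(\eta N)+\iint\eta\eta'PK_\eps=\frac12\iint\nabla w\cdot\nabla w'\,(\eta-\eta')^2K_\eps+\int\eta^2\nabla w\cdot(\nabla K_\eps*\tilde w).
\end{equation}
The kernel $H_\eps=\sum_i\partial_{x_i}\partial_{x_i'}\big((\eta-\eta')^2K_\eps\big)$ is symmetric, has zero integral in each variable, and satisfies $|H_\eps|\le CK$. So the first term on the right equals
$$
\frac12\iint ww'H_\eps=-\frac14\iint(w-w')^2H_\eps\le C[w]^2 .
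$$
In the second term, $\eta$ and $\tilde w$ have separated supports. After an integration by parts it is at most $C\|w\|_{L^\infty}\int|u-c|\omega$. Finally $|u-c|\le C(1+c)$ in $\B_4$, so \eqref{cacc} bounds $[w]^2$ by the right-hand side of \eqref{Ibound}. Since $\Q(\eta N)\ge0$ by \eqref{ineq}, monotone convergence gives \eqref{Ibound}.

With $c=0$ we obtain $I(\B_1)\le C$ and $\Q(\eta N)\le C$. Hence
\begin{equation}\label{BV}
\Big(\int_{\B_1}|V|\Big)^2-\Big|\int_{\B_1}V\Big|^2=\iint_{\B_1\times\B_1}P\le CI(\B_1)\le C .
\end{equation}
As $|\int_{\B_1}V|\le\int_{\partial\B_1}u\le C$, this bounds $\int_{\B_1}|V|$. If $u$ is stable in $\B_8$, scaling gives $\int_{\B_2}|V|\le C$. Then \eqref{ineq} with $\xi=\eta N$ and $\varphi=\eta$ yields $\int_{F(u)}\eta^2\le C$.
\end{proof}

We write $D_k\to D$ if every compact subset of $D$ lies in $D_k$ for large $k$.

\begin{lem}\label{weak}
Let $u_k$ be classical stable solutions in $D_k\to D$, with $u_k\to u$ locally uniformly in $\R^n$. Along a subsequence, $\chi_{\{u_k>0\}}\to\chi_E$ in $L^1_\loc(D)$ for a set $E\supset\{u>0\}\cap D$. We have $\delta\J(u,E)=0$ and $\delta^2\J(u,E)\ge0$ in $D$. In particular, $\chi_E$ is constant on every ball of $D$ in which $u$ vanishes.
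\end{lem}

\begin{proof}
The perimeter bound gives the convergence of the sets, and the variations pass to the limit as explained in Section \ref{second}. If $\xi$ is supported in a ball where $u=0$, then $u_t=u$, and criticality reads $\int_E\dv\xi=0$.
\end{proof}

\subsection{Density estimates and non-degeneracy}
We first show that a phase cannot thin out at larger scales without contributing to $I$.

\begin{lem}\label{quantum}
There is $R\ge8$ with the following property. Let $u$ be a classical stable solution in $\B_R$, and let $A$ be either $\Omega$ or $Z$. If
\begin{equation}\label{quarter}
|A\cap\B_1|=\tfrac14|\B_1|\qquad\text{and}\qquad|A\cap\B_t|\le\tfrac14|\B_t|\quad\text{for }1\le t\le R,
\end{equation}
then $I(\B_R)\ge1/R$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_k$ with $R=k\to\infty$. Each vanishes somewhere in $\B_1$, so a subsequence has a limit $(u,E)$ in $\R^n$ as in Lemma \ref{weak}. Arguing as in \eqref{BV}, for every ball $\B$ we get
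$$
\int_\B|\nabla u_k|-\Big|\int_\B\nabla u_k\Big|\to0 .
$$
The vector $\int_\B\nabla u_k$ is a boundary integral of $u_k$, so it converges to $Du(\B)$. By lower semicontinuity, $|Du|(\B)\le|Du(\B)|$. Therefore $Du=e|Du|$ for a fixed unit vector $e$, and $u$ is a nondecreasing function of $x\cdot e$.

Since $u$ has a zero, $\{u>0\}$ is empty or a half-space. By Lemma \ref{weak}, $E$ is then empty, a half-space or $\R^n$, and so is its complement. None of these sets satisfies \eqref{quarter} for every $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The perimeter bound follows from Lemma \ref{SZ} by scaling and covering.

For the density estimates, fix $A\in\{\Omega,Z\}$. For $r\le1/2$ let $v(r)=|A\cap\B_r|/|\B_r|$, and define
\begin{align*}
m(r)&=\int_{\B_1}u^{(r)},&T(r)&=\int u^{(r)}\omega&&\text{if }A=\Omega,\\
m(r)&=r^{s-n}\rho(\B_r),&T(r)&=\min_{c\in\R}\int|u^{(r)}-c|\,\omega&&\text{if }A=Z .
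\end{align*}
Put $X=m+T$. Since $u(0)=0$, we have $X(r)\le C$, and the minimizing $c$ lies in $[0,C]$. A change of variables gives, for $\theta\le1$,
\begin{equation}\label{Tscale}
T(\theta r)\le\theta^s\int\frac{|u^{(r)}(x)-c|}{(\theta+|x|)^{n+2s}}\,dx,
\end{equation}
where $c=0$ if $A=\Omega$ and $c$ is arbitrary if $A=Z$. In particular $T(r/4)\le CT(r)$. So \eqref{Ibound}, applied to $u^{(r/4)}$, gives
\begin{equation}\label{IX}
I(\B_{r/4})\le Cr^{n-2}X(r).
\end{equation}

\emph{Step 1 - Covering a sparse phase.} Let $v_1=\frac14(8R)^{-n}$. We claim that
\begin{equation}\label{cover}
v(r)\le v_1\quad\Longrightarrow\quad v(r/8)+m(r/8)\le C\,v(r)^{1/n}X(r).
\end{equation}
Let $x\in\overline A\cap\B_{r/8}$. Since $F(u)$ is smooth, $A$ has density at least $1/2$ at $x$. Let $r_x$ be the largest $t\le r/8$ with $|A\cap\B_t(x)|\ge\frac14|\B_t|$. Then
$$
r_x\le(4v(r))^{1/n}r\le r/(8R).
$$
Hence \eqref{quarter} holds at the point $x$ and scale $r_x$, and $I(\B_{Rr_x}(x))\ge r_x^{n-2}/R$.

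By Vitali's lemma, there are disjoint balls $\B_{Rr_j}(x_j)\subset\B_{r/4}$ of this family whose fivefold enlargements $\hat\B_j$ cover $\overline A\cap\B_{r/8}$. Superadditivity and \eqref{IX} give
$$
\sum_jr_j^{n-2}\le Cr^{n-2}X(r).
$$
Each $\hat\B_j$ meets $Z$, so $\int_{\hat\B_j}u\le Cr_j^{n+s}$. Also $\rho(\hat\B_j)\le Cr_j^{n-s}$ by Lemma \ref{basic}, and $|\hat\B_j|\le Cr_j^n$. All three exponents exceed $n-2$ by at least $1$. Since $u$ is carried by $\Omega$ and $\rho$ by $Z$, summing over $j$ proves \eqref{cover}.

\emph{Step 2 - Decay of $X$.} We claim that there is $\theta\in(0,1/16)$ such that
\begin{equation}\label{decay}
X(\theta r)\le\tfrac14X(r)+Cm(r/8).
\end{equation}
Clearly $m(\theta r)\le C_\theta m(r/8)$, so we only have to estimate $T(\theta r)$. If $A=\Omega$, splitting \eqref{Tscale} at $|x|=1/8$ gives $T(\theta r)\le C\theta^sT(r)+C_\theta m(r/8)$.

If $A=Z$, let $\rho_0$ be the restriction of $-Lu^{(r)}$ to $\B_{1/8}$, and let $h=u^{(r)}+I_{2s}\rho_0$. Then $h$ is $s$-harmonic in $\B_{1/8}$, and $\int|h-u^{(r)}|\omega\le Cm(r/8)$. Let $c$ attain $T(r)$, and put $T_h=\int|h-c|\omega\le T(r)+Cm(r/8)$. Interior estimates give $|h(0)-c|\le CT_h$, and $|h(x)-h(0)|\le CT_h|x|$ in $\B_{1/16}$. Using \eqref{Tscale} with the constant $h(0)$, we get
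$$
T(\theta r)\le C\theta^s\Big(1+\int_0^1(\theta+t)^{-2s}dt\Big)T_h+C_\theta m(r/8).
$$
The coefficient of $T_h$ tends to zero with $\theta$, because $s<1$. This proves \eqref{decay}.

\emph{Step 3 - Iteration.} By \eqref{cover} and \eqref{decay}, there are $v_2\in(0,v_1]$ and $C_1$ such that
\begin{equation}\label{iter}
v(r)\le v_2\quad\Longrightarrow\quad X(\theta r)\le\tfrac12X(r)\quad\text{and}\quad v(\theta r)\le C_1X(r).
\end{equation}
Let $C_2$ be a bound for $X$, and choose $k_0$ with $C_1C_22^{-k_0}\le v_2$. Suppose that $v(r)\le\theta^{nk_0}v_2$ for some $r\le1/2$. Then trivially $v(\theta^kr)\le v_2$ for $k\le k_0$.

If this bound holds up to some $k\ge k_0$, then \eqref{iter} gives $X(\theta^kr)\le C_22^{-k}$, and hence $v(\theta^{k+1}r)\le v_2$. So it holds for all $k$. This is impossible, since $F(u)$ is smooth at $0$ and thus $v(t)\to1/2$ as $t\to0$. We conclude that $v(r)\ge\theta^{nk_0}v_2$ for both choices of $A$.

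\emph{Step 4 - Non-degeneracy.} If the last estimate of the theorem fails, scaling gives classical stable solutions $u_k$ in $\B_2$ with $0\in F(u_k)$ and $\sup_{\B_1}u_k\to0$. By Lemma \ref{weak}, a subsequence of $\chi_{\{u_k>0\}}$ converges in $L^1(\B_1)$ to $0$ or to $1$. This contradicts the density estimates.
\end{proof}

\section{Compactness and blow-up analysis}\label{blow}

With Theorem \ref{main1} available, we can carry out the blow-up argument used for minimizers. Fix $M$, and let $\mathcal S(D)$ be the set of all limits $u\not\equiv0$ of sequences as in Lemma \ref{weak}. By a diagonal argument, these classes are preserved by rescalings and by nonzero locally uniform limits.

\begin{lem}\label{conv}
Every $u\in\mathcal S(D)$ satisfies the estimates of Theorem \ref{main1} on density and non-degeneracy, as well as $\delta\J(u,\Omega)=0$ and $\delta^2\J(u,\Omega)\ge0$.

If $u_k\in\mathcal S(D_k)$, $D_k\to D$ and $u_k\to u\not\equiv0$ locally uniformly, then $F(u_k)\to F(u)$ locally in $D$ in the Hausdorff sense. Moreover, $u_k$ vanishes for large $k$ on any compact subset of $D\cap\operatorname{int}Z$.
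\end{lem}

\begin{proof}
Suppose first that the $u_k$ are classical. By the strong maximum principle, $u$ is not $s$-harmonic near any of its zeros. So a ball of $D$ containing a zero of $u$ cannot lie in $\{u_k>0\}$ for infinitely many $k$. It follows that each point of $F(u)$ is a limit of points of $F(u_k)$.

Conversely, non-degeneracy shows that limits of points of $F(u_k)$ belong to $F(u)$. Hence a closed ball of $D\cap\operatorname{int}Z$ eventually misses $F(u_k)$, and then $u_k$ vanishes on it.

Non-degeneracy now passes to $u$. Together with the H\"older bound, it gives $\Omega$ positive lower density at each point of $F(u)$, so $|F(u)|=0$. Thus $E=\Omega$ a.e.\ in Lemma \ref{weak}, and the first statement follows. Once non-degeneracy is known in $\mathcal S$, the same argument applies to arbitrary $u_k\in\mathcal S(D_k)$.
\end{proof}

The next lemma rests on the Weiss type formula, which is known for minimizers \cite{W,A,T}. It requires only criticality.

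\begin{lem}\label{weiss}
Let $u$ be as in Lemma \ref{basic}, with $\delta\J(u,\Omega)=0$ in $D$ and $0\in F(u)$. Every limit of $u^{(r_k)}$ with $r_k\to0$ is $s$-homogeneous. If $D=\R^n$, the same holds for $r_k\to\infty$.
\end{lem}

\begin{proof}
Let $U(X)$, $X=(x,y)$, be the extension of $u$ from \cite{CS}. Let $a=1-2s$, and let $d_s$ be the constant for which $[v]^2$ is $d_s$ times the $y^a$-weighted Dirichlet energy of the extension of $v$.

Take $\Xi=\phi(|X|)X$, where $\phi$ is smooth, constant near $0$, and supported in $[0,r_1)$ with $\B_{r_1}\subset D$. Put $U_t(X)=U(X+t\Xi)$, $\xi=\Xi(\cdot,0)$ and $\varphi=0$. By the Dirichlet principle,
$$
d_s\int y^a\big(|\nabla U_t|^2-|\nabla U|^2\big)\ge\E(t),
$$
with equality at $t=0$. The two sides therefore have the same derivative at $0$. Using $\delta\J=0$ and letting $\phi\to\chi_{[0,r]}$, we get for a.e.\ $r$
\begin{multline*}
(n-2s)\int_{B_r^+}y^a|\nabla U|^2+\frac{n\Lambda}{d_s}|\Omega\cap\B_r|\\
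=r\int_{\partial^+B_r^+}y^a\big(|\nabla U|^2-2(\partial_rU)^2\big)+\frac{r\Lambda}{d_s}\mathcal H^{n-1}(\Omega\cap\partial\B_r).
\end{multline*}
Here $\partial^+$ denotes the spherical part of the boundary. Since $u\rho=0$, we also have $\int_{B_r^+}y^a|\nabla U|^2=\int_{\partial^+B_r^+}y^aU\partial_rU$. These identities show that
$$
W(r)=\frac1{r^n}\Big(\int_{B_r^+}y^a|\nabla U|^2+\frac\Lambda{d_s}|\Omega\cap\B_r|\Big)-\frac s{r^{n+1}}\int_{\partial^+B_r^+}y^aU^2
$$
satisfies
$$
W'(r)=\frac2{r^{n+2}}\int_{\partial^+B_r^+}y^a(X\cdot\nabla U-sU)^2 .
$$
The function $W$ is bounded, by $U\le C|X|^s$ and Caccioppoli's inequality. So $W(t_2r_k)-W(t_1r_k)\to0$ for all $t_2>t_1>0$. By lower semicontinuity, the extension of any limit satisfies $X\cdot\nabla U=sU$.
\end{proof}

We say that $u$ is \emph{$\eps$-flat} in $\B_r$ if, for some unit vector $e$, it vanishes on $\B_r\cap\{x\cdot e\le-\eps r\}$ and is positive on $\B_r\cap\{x\cdot e>\eps r\}$. We use the following known result.

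\begin{thm}[\cite{DSS}, Theorems 1.1 and 5.1; \cite{Ly}]\label{flat}
There are $\bar\eps,\alpha>0$, depending on $n$ and $s$, with the following property. If a viscosity solution of \eqref{FB} is $\bar\eps$-flat in $\B_1$, then $F(u)\cap\B_{1/2}$ is a $C^{1,\alpha}$ graph with universally bounded norm. This graph is $C^\infty$.
\end{thm}

For $u\in\mathcal S(D)$, let $\Sing(u)$ be the set of points of $F(u)$ near which $u$ is not a classical solution.

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $u\in\mathcal S(\B_2)$ is $\bar\eps/4$-flat in $\B_2$. By Lemma \ref{conv}, its classical approximations $u_k$ are eventually $\bar\eps$-flat in $\B_1$. Their free boundaries are then uniformly $C^{1,\alpha}$ in $\B_{1/2}$. In such domains the quotients $u_k/d_k^s$ are locally uniformly H\"older continuous up to the boundary \cite{RS2}. Hence $u$ solves \eqref{FB} pointwise in $\B_{1/2}$, with a $C^{1,\alpha}$ free boundary. By Theorem \ref{flat} it is classical there. Combining this with Lemma \ref{conv}, we see that along a convergent sequence in $\mathcal S$, limits of singular points are singular.

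Blow-up limits belong to $\mathcal S(\R^n)$ by non-degeneracy, and they are homogeneous by Lemma \ref{weiss}. So Federer's dimension reduction applies, as in \cite{W}. If $\Sing(u)\ne\emptyset$, it gives an integer $j$ with $1\le j\le n-\dim_{\mathcal H}\Sing(u)$ and an $s$-homogeneous $w\in\mathcal S(\R^n)$ such that
$$
w(x)=w_0(\bar x)\quad\text{for }x=(\bar x,\hat x)\in\R^j\times\R^{n-j},\qquad\Sing(w)=\{\bar x=0\}.
$$

If $j=1$, the density estimates give $w_0=c\,(\pm\bar x)_+^s$, and \eqref{first} gives $c=1$. Then $w$ has no singular points. So $j\ge2$, and $w_0$ is a classical solution in $\R^j\setminus\{0\}$ which is not a half-space solution.

To see that $w_0$ is stable, take a variation $(\xi_0,\varphi_0)$ of $w_0$ and a cut-off $\psi\in C_c^\infty(\R^{n-j})$ with $\int\psi^2=1$. Apply the variation $\psi(\hat x/\ell)(\xi_0,\varphi_0)(\bar x)$ to $w$, and divide $\delta^2\J$ by $\ell^{n-j}$. The integral of $K$ over $\hat x$ is the kernel of $(-\Delta)^s$ in $\R^j$. So, by dominated convergence, the result tends to the second variation of $w_0$ as $\ell\to\infty$. Hence $j\ge\nst$, which proves both assertions on $\Sing(u)$.

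Finally let $n<\nst$. We claim that every $u$ as in Theorem \ref{main1} is $\bar\eps$-flat in some $\B_r\subset\B_1$ with $r\ge2r_0(n,s,M)$. Otherwise a sequence of counterexamples with $r_0\to0$ would have a limit in $\mathcal S(\B_1)$ which is classical at the free boundary point $0$. This limit is as flat as we like at some fixed scale, contrary to Lemma \ref{conv}. Theorem \ref{flat} now gives the last assertion.
\end{proof}

\section{Stable cones in low dimension}\label{cones}

In this Section $u\not\equiv0$ is an $s$-homogeneous classical stable solution in $\R^n\setminus\{0\}$. Our aim is to show that $N$ is constant. Then $u$ is a nondecreasing homogeneous function of one variable, hence a half-space solution.

\subsection{Stability on the sphere}
Let $\mu=|V|\mathcal H^{n-1}$ on $S^{n-1}$. For $x,x'\in S^{n-1}$ we define
\begin{align*}
k(x,x')&=\int_0^\infty t^{n+s-2}K(x-tx')\,dt,\\
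b(x,x')&=\frac12\int_0^\infty\big(1-t^{-\frac{n-2}2}\big)^2\,t^{n+s-2}K(x-tx')\,dt,
\end{align*}
and
$$
H(x)=\int k\,(1-N\cdot N')\,d\mu' .
$$

\begin{prop}\label{sphere}
For every $e\in\R^n$, the function $f=1-N\cdot e$ satisfies
\begin{equation}\label{sph}
\int H\,d\mu\le\iint b\,ff'\,d\mu\,d\mu'<\infty .
\end{equation}
\end{prop}

\begin{proof}
Let $\eta=|x|^{-\frac{n-2}2}\psi(\ell^{-1}\log|x|)$, where $\psi\in C_c^\infty(\R)$, $\int\psi^2=1$ and $\ell\ge1$. We take $\xi=\eta(N-e)$, so that $\xi\cdot V=\eta f|V|$. Since $(N-e)\cdot N'=f'-(1-N\cdot N')$,
$$
\Q_\eps(\xi)=\frac12\iint(\eta-\eta')^2ff'|V||V'|K_\eps-\iint\eta^2fPK_\eps .
$$
Away from the origin $|V|\le Cd^{s-1}$ locally, so $\int_{\B_t(x)}|V|\le Ct^{n+s-1}$ for small $t$. As $s<1$, this gives $\iint(\eta-\eta')^2|V||V'|K<\infty$. For $e=0$, stability and monotone convergence then give $\iint\eta^2PK<\infty$. For general $e$ we can now use dominated convergence, and we obtain
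\begin{equation}\label{fP}
\iint\eta^2fPK\le\frac12\iint(\eta-\eta')^2ff'|V||V'|K .
\end{equation}

Next we apply \eqref{anti} to $\Theta=\eta^2(N\otimes e-e\otimes N)$. We have
$$
\Theta V\cdot V'=\eta^2\big(|V||V'|(N-N')\cdot e-(N\cdot e)P\big),
$$
and therefore
$$
\iint\eta^2(N\cdot e)PK=\lim_{\eps\to0}\frac12\iint(\eta^2-\eta'^2)\,(N-N')\cdot e\ |V||V'|K_\eps .
$$
The last integral is zero. Indeed, exchanging $|x|$ and $|x'|$ while keeping their directions changes only the sign of $\eta^2-\eta'^2$. Thus the left-hand side of \eqref{fP} equals $\iint\eta^2PK$, which in polar coordinates is $\ell\int H\,d\mu$.

On the right-hand side we put $t=|x'|/|x|$ and divide by $\ell$. We get the double integral in \eqref{sph}, with $(1-t^{-\frac{n-2}2})^2$ replaced by
$$
\int_\R\Big(\psi(z)-t^{-\frac{n-2}2}\psi\big(z+\ell^{-1}\log t\big)\Big)^2dz\le C(1+t^{2-n})\min\{1,\log^2t\}.
$$
This majorant is integrable, by the same growth bound on $|V|$. Letting $\ell\to\infty$ gives \eqref{sph}.
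\end{proof}

\subsection{A calibration in dimension three}
Let $n=3$. For $x,x'\in S^2$ let $\vartheta$ be their angle, and put $\sigma=\sin(\vartheta/2)$. The following lemma says that $\mu$ can concentrate near a point only if $N$ turns there. Its proof uses only the fact that $V$ is a homogeneous gradient.

\begin{lem}\label{calib}
Let $s\le1/4$ and $\kappa=31/40$. At every $x\in S^2\cap\Omega$ with $V(x)\ne0$,
$$
\int(\sigma^{-1/2}-1)\,d\mu'\le\kappa\int(1+N\cdot N')\,d\mu'+\frac14\int(\sigma^{-2}-1)(1-N\cdot N')\,d\mu' .
$$
\end{lem}

\begin{proof}
We use spherical coordinates $(r,\vartheta,\phi)$ for $x'$, with pole $x$. The vector $N=N(x)$ is fixed. Put $z=\sqrt{\vartheta/2}$ and
$$
\gamma(\vartheta)=(4z-5z^2)_+,\qquad Y=r^{-1-s}\gamma\,e_\vartheta .
$$
The field $(\dv Y)N-(N\cdot\nabla)Y$ is divergence free in $\R^3\setminus\{0\}$, in the sense of distributions. On the sphere it equals $\mathbf AN$, where in the frame $(e_r,e_\vartheta,e_\phi)$
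$$
\mathbf A=\begin{pmatrix}\dot\gamma+\gamma\cot\vartheta&\gamma&0\\(1+s)\gamma&\gamma\cot\vartheta&0\\0&0&\dot\gamma\end{pmatrix},\qquad\dot\gamma=\frac{d\gamma}{d\vartheta}.
$$
This matrix is bounded except for an integrable singularity at $x$, where $u$ is smooth. The product of the field with $u$ is homogeneous of degree $-2$, so its divergence has zero integral over $S^2$. That is,
$$
\int N'\cdot\mathbf AN\,d\mu'=0 .
$$

Write $\beta=\sigma^{-1/2}-1$ and $\lambda=\sigma^{-2}-1$. It now suffices to prove, for all unit vectors $N$ and $N'$, that
$$
\beta\le N'\cdot\mathbf AN+\kappa(1+N\cdot N')+\tfrac\lambda4(1-N\cdot N').
$$
Let $\mathbf S$ be the symmetric part of $\mathbf A$, and set $p=N+N'$ and $q=N-N'$. Multiplied by $4$, the inequality becomes
\begin{equation}\label{pq}
p\cdot(\mathbf S-\beta+2\kappa)p+q\cdot(\tfrac\lambda2-\beta-\mathbf S)q+p\cdot(\mathbf A-\mathbf A^T)q\ge0 .
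\end{equation}
If $z>4/5$, then $\mathbf A=0$, $\beta<1$ and $\beta\le\lambda/4$, so \eqref{pq} holds.

Assume from now on that $z\le4/5$, that is, $\vartheta\le32/25$. We have
$$
0\le\gamma\le\tfrac45,\qquad\dot\gamma=\tfrac1z-\tfrac52,\qquad g:=\tfrac\gamma\vartheta=\tfrac2z-\tfrac52 .
$$
We also use three elementary bounds:
$$
\beta\le\tfrac1z-\tfrac{19}{20}=\dot\gamma+2\kappa,\qquad
\lambda=\cot^2(z^2)\ge z^{-4}-\tfrac23,\qquad
\tfrac1\vartheta-\tfrac{2\vartheta}5\le\cot\vartheta\le\tfrac1\vartheta .
$$
The first follows from $\sigma\ge z^2(1-z^4/6)$, which gives $\sigma^{-1/2}\le1/z+z^3/11$. For the third, $(1/\vartheta-\cot\vartheta)/\vartheta$ is increasing and is less than $0.38$ at $32/25$.

Let $\mathbf S_0$ be the $(e_r,e_\vartheta)$ block of $\mathbf S$, and let $p_0,q_0$ be the corresponding parts of $p,q$. The off-diagonal entry of $\mathbf S_0$ lies in $[0,\frac98\gamma]$. The last term of \eqref{pq} is at least $-\frac\gamma8(|p_0|^2+|q_0|^2)$. Since $\beta-2\kappa\le\dot\gamma$, it is enough to check that
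\begin{equation}\label{two}
\mathbf S_0\ge\dot\gamma+\tfrac\gamma8\qquad\text{and}\qquad\mathbf S\le\tfrac\lambda2-\beta-\tfrac\gamma8 .
\end{equation}

For the first inequality we use $\max_{z>0}(c_1z^3-c_2z^4)=27c_1^4/(256c_2^3)$. The diagonal entries of $\mathbf S_0-\dot\gamma-\frac\gamma8$ are
$$
a_1=\gamma(\cot\vartheta-\tfrac18),\qquad a_2=\gamma\cot\vartheta-\dot\gamma-\tfrac\gamma8 .
$$
The lower bound on $\cot\vartheta$ gives
$$
a_2\ge\tfrac1z-\tfrac45(4z^3-5z^4)-\tfrac1{10}\ge1.25-0.173-0.1=0.977 .
$$
It also gives
$$
2z^2\big(\cot\vartheta-\tfrac18-1.3\,\gamma\big)\ge1-\tfrac{z^2}4-(10.4z^3-11.4z^4)\ge1-0.16-0.833>0,
$$
so $a_1\ge1.3\,\gamma^2$. Hence $a_1a_2\ge1.27\,\gamma^2\ge(\frac98\gamma)^2$, as required.

For the second inequality, the largest eigenvalue of $\mathbf S$ is at most $\gamma\cot\vartheta+\dot\gamma_++\frac98\gamma$. We have $\gamma\cot\vartheta\le g$, $\dot\gamma_+\le g/2$ and $\frac54\gamma\le1.6\,g$. With $w=1/z$, it follows that
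$$
\mathbf S+\beta+\tfrac\gamma8\le3.1\,g+w-0.95=7.2\,w-8.7 .
$$
Finally $\max_w(7.2w-w^4/2)=5.4\cdot3.6^{1/3}<8.3$. So the right-hand side is less than $w^4/2-0.4\le\lambda/2$. This proves \eqref{two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
If $n=2$, then $b=0$. By \eqref{sph}, $H=0$ $\mu$-a.e., so $N$ is constant.

Let $n=3$ and $s\le1/4$. With $\tau=\frac12(t^{1/2}-t^{-1/2})$ we have $|x-tx'|^2=4t(\tau^2+\sigma^2)$. We change variables and divide $k$ and $b$ by the same positive constant, which does not affect \eqref{sph}. This gives
$$
k=\sigma^{-2-2s},\qquad b(\sigma)=\frac1{c_s}\int_\R\frac{1-(1+\tau^2)^{-1/2}}{(\tau^2+\sigma^2)^{3/2+s}}\,d\tau,\qquad c_s=\int_\R\frac{d\tau}{(1+\tau^2)^{3/2+s}} .
$$
Since $1-(1+\tau^2)^{-1/2}\le\tau^2/2$ and $\int\tau^2(1+\tau^2)^{-5/2-s}d\tau=c_s/(3+2s)$, we get $-\frac{db}{d\sigma}\le\frac12\sigma^{-1-2s}\le\frac12\sigma^{-3/2}$. Therefore
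\begin{equation}\label{bbound}
b(\sigma)\le b(1)+\sigma^{-1/2}-1 .
\end{equation}
Next, $1-b(1)$ is the mean of $(1+\tau^2)^{-1/2}$ with respect to the weight $(1+\tau^2)^{-3/2-s}$. By Chebyshev's integral inequality it increases with $s$, and for $s=0$ it equals $\pi/4$. Thus
\begin{equation}\label{gap}
1-b(1)\ge\pi/4>\kappa .
\end{equation}

Let $T=\mu(S^2)$, and choose $e=T^{-1}\int N\,d\mu$. Then $0\le f\le2$, and
$$
\int f\,d\mu=T(1-|e|^2),\qquad\int(1-N\cdot N')\,d\mu'=Tf,\qquad\int(1+N\cdot N')\,d\mu'=T(2-f).
$$
Put $\tilde H=\int(\sigma^{-2}-1)(1-N\cdot N')\,d\mu'$, so that $H\ge Tf+\tilde H$. We combine \eqref{sph}, \eqref{bbound}, the inequality $2ff'\le f^2+f'^2$ and Lemma \ref{calib}:
\begin{align*}
T\int f\,d\mu+\int\tilde H\,d\mu&\le b(1)\Big(\int f\,d\mu\Big)^2+\kappa T\int f^2(2-f)\,d\mu+\frac14\int f^2\tilde H\,d\mu\\
&\le\big(b(1)+\kappa\big)\,T\int f\,d\mu+\int\tilde H\,d\mu .
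\end{align*}
In the last line we used $\int f\,d\mu\le T$, $f(2-f)\le1$ and $f^2\le4$. All terms are finite, so \eqref{gap} forces $\int f\,d\mu=0$. Hence $|e|=1$ and $N=e$ $\mu$-a.e.
\end{proof}

\section{Classification of entire solutions}\label{entire}

We conclude with a blow-down argument. It uses two known rigidity results.
\begin{itemize}
\item A function with finite $C^{0,s}(\R^n)$ seminorm, which is $s$-harmonic in $\{x\cdot e>0\}$ and zero elsewhere, is a multiple of $(x\cdot e)_+^s$; see Ros-Oton and Serra \cite{RS1}.
\item Let $G$ be a bounded open set of class $C^2$, and let $v\in C^{0,s}(\R^n)$ equal a constant $c>0$ on $\overline G$. Suppose that outside $\overline G$ the function $v$ is $s$-harmonic, satisfies $0\le v<c$, and tends to zero at infinity. If $(c-v)/d^s$ is constant on $\partial G$, then $G$ is a ball and $v$ is radial; see Soave and Valdinoci \cite{SV}.
\end{itemize}

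\begin{proof}[Proof of Theorem \ref{main3}]
Let $u$ be stable outside a compact set. We may assume that $0\in F(u)$.

\emph{Case 1: $F(u)$ is unbounded.} Choose $x_k\in F(u)$ with $r_k=|x_k|\to\infty$. A subsequence of $u^{(r_k)}$ converges locally uniformly to a function $w$. Non-degeneracy at the points $x_k/r_k$ shows that $w\not\equiv0$, so $w\in\mathcal S(\R^n\setminus\{0\})$. By Lemma \ref{weiss}, $w$ is homogeneous. By Theorem \ref{main2}, it is a classical stable solution away from the origin. As $n<\nst$, it is a half-space solution.

Lemma \ref{conv} now shows that $u^{(r_k)}$ is $\bar\eps$-flat in $\B_1$ for large $k$. Note that flatness imposes no condition in $\B_{\bar\eps}$. By Theorem \ref{flat}, $F(u)\cap\B_{r_k/2}$ is a graph on which
$$
[\nu]_{C^{0,\alpha}}\le Cr_k^{-\alpha}.
$$
Letting $k\to\infty$, we find that $\Omega$ is a half-space. The first rigidity result and \eqref{FB} give $u=(x\cdot e)^s_+$.

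\emph{Case 2: $F(u)$ is bounded.} Since $n\ge2$, one of $\Omega$ and $Z$ is bounded. If $\Omega$ were bounded, the maximum principle would give $u\equiv0$. So $Z$ is compact, and $\rho$ is a finite measure.

The function $u+I_{2s}\rho$ is nonnegative and $s$-harmonic in $\R^n$, hence equal to a constant $c>0$. Then $v=c-u=I_{2s}\rho$ satisfies the hypotheses of the second rigidity result, with $G=\operatorname{int}Z$. Thus $Z$ is a ball and $u$ is radial.

This proves part 2. If $u$ is stable in all of $\R^n$, the density estimate of Theorem \ref{main1} holds at every scale. So $Z$ cannot be compact, and part 1 follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} N. Abatangelo and X. Ros-Oton. Obstacle problems for integro-differential operators: higher regularity of free boundaries. \emph{Adv. Math.} 360, 2020.

\bibitem{A} M. Allen. Separation of a lower dimensional free boundary in a two-phase problem. \emph{Math. Res. Lett.} 19, 2012.

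\bibitem{BRW} B. Barrios, X. Ros-Oton and M. Weidner. Higher regularity in nonlocal free boundary problems. arXiv:2507.20581.

\bibitem{CCS} X. Cabr\'e, E. Cinti and J. Serra. Stable solutions to the fractional Allen--Cahn equation in the nonlocal perimeter regime. \emph{Amer. J. Math.} 147, 2025.

\bibitem{CJK} L. Caffarelli, D. Jerison and C. Kenig. Global energy minimizers for free boundary problems and full regularity in three dimensions. \emph{Contemp. Math.} 350, 2004.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and Y. Sire. Variational problems with free boundaries for the fractional Laplacian. \emph{J. Eur. Math. Soc.} 12, 2010.

\bibitem{CS} L. Caffarelli and L. Silvestre. An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations} 32, 2007.

\bibitem{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli and J. Serra. Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional. arXiv:2503.21245.

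\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci. Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces. \emph{J. Differential Geom.} 112, 2019.

\bibitem{DDW} J. D\'avila, M. del Pino and J. Wei. Nonlocal $s$-minimal surfaces and Lawson cones. \emph{J. Differential Geom.} 109, 2018.

\bibitem{DS} D. De Silva and O. Savin. Regularity of Lipschitz free boundaries for the thin one-phase problem. \emph{J. Eur. Math. Soc.} 17, 2015.

\bibitem{DSS} D. De Silva, O. Savin and Y. Sire. A one-phase problem for the fractional Laplacian: regularity of flat free boundaries. \emph{Bull. Inst. Math. Acad. Sin.} 9, 2014. arXiv:1401.6443.

\bibitem{DFW} S. M. Djitte, M. M. Fall and T. Weth. A generalized fractional Pohozaev identity and applications. \emph{Adv. Calc. Var.} 17, 2024.

\bibitem{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris and Y. Sire. Minimizers for the thin one-phase free boundary problem. \emph{Comm. Pure Appl. Math.} 74, 2021.

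\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton. Stable cones in the thin one-phase problem. \emph{Amer. J. Math.} 146, 2024. arXiv:2009.11626.

\bibitem{FRb} X. Fern\'andez-Real and X. Ros-Oton. \emph{Integro-Differential Elliptic Equations}. Birkh\"auser, 2024.

\bibitem{FS} X. Fern\'andez-Real and J. Serra. The stability conjecture for the Bernoulli problem in dimension four. arXiv:2609.05669.

\bibitem{G} G. Grubb. Fractional Laplacians on domains, a development of H\"ormander's theory of $\mu$-transmission pseudodifferential operators. \emph{Adv. Math.} 268, 2015.

\bibitem{KW} N. Kamburov and K. Wang. Nondegeneracy for stable solutions to the one-phase free boundary problem. \emph{Math. Ann.} 388, 2024.

\bibitem{LZ} Z. Long and J. Zhou. Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem. arXiv:2611.22799.

\bibitem{Ly} R. Lyu. $C^\infty$ regularity for the free boundary of one-phase fractional Laplacian problem. arXiv:2509.00609.

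\bibitem{O} OpenAI. The critical dimension for one-phase Bernoulli minimizers. Preprint, 2026, github.com/openai/math.

\bibitem{RS1} X. Ros-Oton and J. Serra. Regularity theory for general stable operators. \emph{J. Differential Equations} 260, 2016.

\bibitem{RS2} X. Ros-Oton and J. Serra. Boundary regularity estimates for nonlocal elliptic equations in $C^1$ and $C^{1,\alpha}$ domains. \emph{Ann. Mat. Pura Appl.} 196, 2017.

\bibitem{SV} N. Soave and E. Valdinoci. Overdetermined problems for the fractional Laplacian in exterior and annular sets. \emph{J. Anal. Math.} 137, 2019.

\bibitem{SZ} P. Sternberg and K. Zumbrun. Connectivity of phase boundaries in strictly convex domains. \emph{Arch. Rational Mech. Anal.} 141, 1998.

\bibitem{T} G. Tortone. Regularity of shape optimizers for some spectral fractional problems. arXiv:2104.12095.

\bibitem{Ts} R. Tsiamis. Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero. arXiv:2608.21340.

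\bibitem{W} G. S. Weiss. Partial regularity for a minimum problem with free boundary. \emph{J. Geom. Anal.} 9, 1999.

\bibitem{X} \emph{Stable, $s$-minimal cones in $\R^3$ are flat}. Preprint, arXiv:2612.44703.

\end{thebibliography}
\end{document}
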